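\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\renewcommand{\div}{\operatorname{div}}
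\DeclareMathOperator{\dist}{dist}

\title[Density and non-uniqueness for SQG]{On density and non-uniqueness results \\ for the SQG equation \\ up to the sharp integrability exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The surface quasi-geostrophic (SQG) equation is a continuity equation whose vector field is a Riesz transform of the transported density. It has global weak solutions in $L^\infty_tL^2_x$, by a theorem of Resnick, and solutions in $L^3_{t,x}$ conserve the Hamiltonian. We prove that, for every $p<3$, every smooth datum has infinitely many weak solutions in $C_tL^p_x$, with no external force, which do not conserve the Hamiltonian. Hence uniqueness fails in Resnick's class, and the exponent $3$ is sharp. We also prove that these counterexamples accumulate at every smooth solution in the strong topology. The non-uniqueness persists under any supercritical dissipation.
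\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the SQG equation on the torus $\T^2=\R^2/\Z^2$,
\begin{equation}\label{eq:SQG}
\partial_t\theta+\div(\theta u)+\nu\Lambda^\alpha\theta=0,\qquad u=\cT\theta:=\nabla^\perp\Lambda^{-1}\theta ,
\end{equation}
on a time interval $[0,T]$. Here $\Lambda=(-\Delta)^{1/2}$ and $\nabla^\perp=(-\partial_2,\partial_1)$. The numbers $\nu\ge0$ and $\alpha\in(0,1)$ are fixed, and the main case is $\nu=0$. Data and solutions have zero mean in space. A \emph{weak solution} is a function $\theta\in L^\infty_tL^2_x$ which solves \eqref{eq:SQG} in the sense of distributions. We first find the exact Lebesgue exponent below which a solution can arise from the zero datum. We then ask how abundant the counterexamples are.

\subsection{Non-uniqueness results}

\subsubsection{The case of the linear equation}
Our starting point is the work of Cianfrocca and Modena \cite{CM} on the equation $\partial_t\rho+\div(\rho u)=0$, with $u\in L^1_tL^q_x$ and $\rho\in L^\infty_tL^{q'}_x$. They show that uniqueness holds for a residual set of fields, and that Sobolev counterexamples of the type built in \cite{MS,BCK} are nonetheless dense. The sharp range of uniqueness for Sobolev fields has since been found also for signed densities \cite{CS,H}.

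In all these counterexamples the vector field can be chosen freely. The questions that motivate the linear theory (see e.g.\ \cite{BCK,CCK}) concern fluid equations, where the field is determined by the density. Equation \eqref{eq:SQG} is the basic model of this kind in the setting of \cite{CM}: one has $\|u\|_{L^2}=\|\theta\|_{L^2}$, which corresponds to $q=q'=2$.

\subsubsection{The sharp exponent for SQG}
Smooth data have a local smooth solution \cite{CMT,CC}. Resnick \cite{R} proved that every datum in $L^2$ has a global weak solution, and Marchand \cite{Ma} extended the existence theory to $L^p$, $p>4/3$. Whether weak solutions in $L^\infty_tL^2_x$ are unique is a long-standing question, see \cite{DLS,BSV}.

Smooth solutions satisfy
\begin{equation}\label{eq:balance}
\cH(\theta(t))+\nu\int_0^t\|\Lambda^{\frac{\alpha-1}2}\theta\|_{L^2}^2\,dt'=\cH(\theta(0)),\qquad \cH(\theta):=\tfrac12\|\Lambda^{-\frac12}\theta\|_{L^2}^2 .
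\end{equation}
Isett and Vicol \cite{IV} observed that the conservation of the Hamiltonian $\cH$ needs only $\theta\in L^3_{t,x}$ (see Lemma \ref{l:balance}). Our first theorem says that, below this exponent, both \eqref{eq:balance} and uniqueness fail.

\begin{maintheorem}[Sharp non-uniqueness]\label{thm:A}
Let $T>0$.
\begin{enumerate}[label=(\roman*)]
\item Let $2\le p<3$. Every $\theta_0\in C^\infty(\T^2)$ is the initial datum of infinitely many weak solutions $\theta\in C([0,T];L^p(\T^2))$ of \eqref{eq:SQG} which violate \eqref{eq:balance}. If $\nu=0$, any two smooth states are the values at $t=0$ and $t=T$ of a weak solution in this space.
\item Let $p\ge2$. A nonzero weak solution in $C([0,T];L^p(\T^2))$ with $\theta(0)=0$ exists if and only if $p<3$.
\end{enumerate}
\end{maintheorem}

\subsection{Density results}
The next statement is a nonlinear counterpart of the density theorem of \cite{CM}.

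\begin{maintheorem}[Density of counterexamples]\label{thm:B}
Let $2\le p<3$.
\begin{enumerate}[label=(\roman*)]
\item For every $\sigma>1/2$, the weak solutions in $C([0,T];L^p)$ are dense in the space of zero mean elements of $C([0,T];H^{-\sigma})$.
\item If $\nu=0$, every smooth solution on $[0,T]$ is the limit in $C([0,T];L^p)$ of weak solutions with the same initial datum and non-constant Hamiltonian.
\end{enumerate}
\end{maintheorem}

Both theorems follow from one result on the correction of approximate solutions. Denote the defect of a function $\theta$ by
\[
\cE(\theta):=\partial_t\theta+\cT\theta\cdot\nabla\theta+\nu\Lambda^\alpha\theta .
\]

\begin{maintheorem}[Correction of approximate solutions]\label{thm:C}
Let $2\le p<3$ and $\sigma>1/2$. There is $s>0$ with the following property. Let $\bar\theta\in C^\infty([0,T]\times\T^2)$ have zero mean, and assume $\cE(\bar\theta)=0$ for $t$ outside a compact set $\bar\Sigma\subset(0,T)$. Let $\e>0$.
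\begin{enumerate}[label=(\roman*)]
\item There is a weak solution $\theta\in C([0,T];W^{s,p}(\T^2))$ such that $\theta(t)=\bar\theta(t)$ whenever $\dist(t,\bar\Sigma)\ge\e$, and $\sup_t\|\theta(t)-\bar\theta(t)\|_{H^{-\sigma}}\le\e$.
\item If $\|\cE(\bar\theta)\|_{L^\infty}\le\e_0$, one can also obtain $\sup_t\|\theta(t)-\bar\theta(t)\|_{W^{s,p}}\le\e$. Here $\e_0>0$ depends on $\e$ and $\bar\Sigma$, and it depends on $\bar\theta$ only through upper bounds for its $C^m$ norms.
\end{enumerate}
\end{maintheorem}

\begin{remark}
Theorem \ref{thm:B}(i) is false for $\sigma=1/2$. Indeed, by Lemma \ref{l:stress} the nonlinearity is continuous from $H^{-1/2}$ to distributions.
\end{remark}

\begin{remark}
Let $\nu=0$ and let $\theta\ne0$ be a solution with zero datum. Then $u=\cT\theta$ fails the uniqueness property of \cite{CM} with $q=2$. Thus the nonlinear equation itself produces fields in the exceptional meager set of \cite{CM}.
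\end{remark}

\begin{remark}
We impose no admissibility condition, such as the monotonicity of $\|\theta(t)\|_{L^2}$. We make no claim about uniqueness for nonzero data when $p\ge3$.
\end{remark}

\subsection{Comments on literature}
Buckmaster, Shkoller and Vicol \cite{BSV} proved non-uniqueness for SQG in a class of distributions with $\Lambda^{-1}\theta\in C^\beta$, $\beta<4/5$; see also \cite{IM}. Dai, Giri and Radu \cite{DGR} and Looi and Isett \cite{LI} reached every $\beta<1$, which is sharp on the H\"older scale. These solutions have negative regularity and are not known to be functions. On the Lebesgue scale, the moving dipoles used in \cite{BCK2} for the Euler equations were adapted to SQG in \cite{BJN}, with $p$ slightly larger than $4/3$. With an external force, non-uniqueness holds in much more regular classes \cite{CFMS}. To our knowledge, no solution of the unforced equation violating \eqref{eq:balance} was known for any $p\ge2$. The recent examples \cite{Co,HQSZ} for the planar Euler equations have a different nature, since they start from special singular data.

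Our proof is a convex integration scheme, and it borrows several ideas. Concentration in space goes back to \cite{BV,MS}, and concentration compatible with an Onsager-critical scaling to \cite{NV}. Separating the building blocks in time comes from \cite{CL}, and removing the resulting error by repeated linear corrections is the Newton step of \cite{GR}. Pointwise inductive bounds in terms of a weight are used in \cite{GKN}. Lemma \ref{l:wkb} is a classical expansion, used in this context in \cite{IV}.

The new ingredient is the building block. Suppose that a stress of size $\delta$, at unit frequency, is corrected by a wave of frequency $N$ which occupies a fraction $1/K$ of the area. The amplitude $A$ of the wave satisfies $A^2=\delta NK$, and its transport produces a stress of size $A/N^2$. If this is the largest error, the step can be repeated as soon as $A^3\gg K$, while the wave is small in $L^p$ if $A^p\ll K$. This gives the exponent $3$. A general concentrated wave, however, interacts with itself and produces the larger stress $A^2/N^2$.

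We cancel this term by using thin \emph{ribbons along closed curves}. The curves move with the flow, but the height and the width of each ribbon are kept constant along it. Such ribbons generate only special stresses, and we show that few families of them suffice to approximate any stress to high order.

\medskip
Here is the plan of the paper. Section \ref{s:stress} contains two preliminary identities. In Section \ref{s:main} we state a Main Proposition and deduce the three theorems from it. The approximation of a stress by closed curves is carried out in Section \ref{s:curves}, and the ribbons are studied in Section \ref{s:block}. Section \ref{s:proof} proves the Main Proposition.

\section{The nonlinearity in stress form}\label{s:stress}

A \emph{stress} is a field $R$ of symmetric $2\times2$ matrices. We set
\[
\cD R:=\nabla^\perp\cdot\div R=\partial_1\partial_2(R_{22}-R_{11})+(\partial_1^2-\partial_2^2)R_{12}.
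\]
Thus $\cD R$ depends only on the traceless part $\mathring R$. Let $\cA$ be the Fourier multiplier with symbol $-(\xi^\perp\otimes\xi+\xi\otimes\xi^\perp)/|\xi|^4$. All homogeneous symbols are set to zero at $\xi=0$. Then $\cD\cA f=f$ if $f$ has zero mean. Finally, let
\[
B(f,g):=-\frac12\int_0^\infty\big(e^{-z\Lambda}\cT f\otimes e^{-z\Lambda}\cT g+e^{-z\Lambda}\cT g\otimes e^{-z\Lambda}\cT f\big)\,dz .
\]
This is a form of the classical Maxwell stress of the harmonic extension.

\begin{lemma}\label{l:stress}
For smooth periodic $f,g$ one has $\cT f\cdot\nabla g+\cT g\cdot\nabla f=2\cD B(f,g)$, and $\|B(f,g)\|_{L^1}\le\|\Lambda^{-1/2}f\|_{L^2}\|\Lambda^{-1/2}g\|_{L^2}$.
\end{lemma}

\begin{proof}
For the identity we may take $f=g$, by polarization. The function $\psi=e^{-z\Lambda}\Lambda^{-1}f$ satisfies $\Delta\psi=-\partial_z^2\psi$. Hence
\[
\cD(\nabla^\perp\psi\otimes\nabla^\perp\psi)=\nabla^\perp\psi\cdot\nabla\Delta\psi=-\partial_z(\nabla^\perp\psi\cdot\nabla\partial_z\psi).
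\]
We integrate in $z$ and use that $\nabla\partial_z\psi=-\nabla f$ at $z=0$. The bound follows from the Cauchy--Schwarz inequality and Plancherel's theorem.
\end{proof}

For completeness we recall the argument of \cite{IV}.

\begin{lemma}\label{l:balance}
Every weak solution in $C([0,T];L^3)$ satisfies \eqref{eq:balance}.
\end{lemma}

\begin{proof}
Let a subscript $\e$ denote mollification in space. Then
\[
\frac{d}{dt}\cH(\theta_\e)+\nu\|\Lambda^{\frac{\alpha-1}2}\theta_\e\|_{L^2}^2=\int(\theta u)_\e\cdot\nabla\Lambda^{-1}\theta_\e\,dx .
\]
Since $\theta u\in C_tL^{3/2}_x$ and $\nabla\Lambda^{-1}\theta\in C_tL^3_x$, the right-hand side tends to $\int\theta u\cdot\nabla\Lambda^{-1}\theta\,dx$, uniformly in time. This vanishes because $u\perp\nabla\Lambda^{-1}\theta$.
\end{proof}

\section{Main Proposition and proof of the theorems}\label{s:main}

\subsection{Parameters and subsolutions}
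We may assume $2<p<3$ and $1/2<\sigma\le1$. Fix a number $k$ and then an integer $J$ such that
\begin{equation}\label{eq:kJ}
\tfrac13<k<\tfrac1p,\qquad J\big(k-\tfrac13\big)\ge50,\qquad J(1-\alpha)\ge6,\qquad J\big(\sigma-\tfrac12\big)\ge3 .
\end{equation}
Note that $k<1/2$. Each step of the iteration depends on a large $Q\in8\N$, through
\[
M:=Q^J,\quad K:=M^{J/5},\quad N:=K^4,\quad \lambda:=K^{5J}=Q^{J^3},\quad \delta:=N^{-1}K^{-1/3}.
\]
By \eqref{eq:kJ},
\begin{equation}\label{eq:KM}
K^{k-1/3}\ge M^{10},\qquad K\ge M^{60}.
\end{equation}
The next step has parameter $Q_+:=8\lceil Q(NM)^{1/J^3}\rceil$, and we denote its quantities by a subscript $+$. Since $\delta=\lambda^{-13/(15J)}$ and $NM\le M^J$, we have
\begin{equation}\label{eq:next}
NM\le\lambda_+/\lambda\le CNM,\qquad \delta/\delta_+\le CM,\qquad Q_+\ge Q^{1+1/J^2}.
\end{equation}
The function $\bar\theta$ of Theorem \ref{thm:C} is fixed from now on. All constants, including those hidden in $\lesssim$ and $\approx$, may depend on $p,k,J,\nu,\alpha$ and on upper bounds for the $C^m$ norms of $\bar\theta$. They do not depend on $Q$ or on the subsolution.

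\begin{definition}\label{d:sub}
A \emph{$Q$-subsolution} is a triple $(\theta,R,U)$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The weight $U:\R\times\T^2\to[1,\lambda]$ is Lipschitz, and
\[
U(t,x)\le U(t,y)(1+\lambda|x-y|)^k,\qquad|\partial_tU|\le\lambda U^2 .
\]
\item The function $\theta-\bar\theta$ is Lipschitz on $[0,T]\times\T^2$, has zero mean, and has Fourier support in $\{|\xi|\le\lambda\}$.
\item $R$ is a measurable stress, $\cE(\theta)=\cD R$, and
\[
|\theta|+|\cT\theta|\le U,\qquad |R|\le\delta\,U^2/\lambda .
\]
\end{enumerate}
\end{definition}

\begin{proposition}[Main Proposition]\label{p:main}
There are constants $C_0$ and $Q_*$ with the following property. Let $Q\ge Q_*$ and let $(\theta,R,U)$ be a $Q$-subsolution, with $R=0$ for $t$ outside a compact set $\Sigma\subset(1/\lambda,T-1/\lambda)$. Then there is a $Q_+$-subsolution $(\theta_+,R_+,U_+)$ such that
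\begin{enumerate}[label=(\alph*)]
\item $\|U_+(t)\|_{L^p}\le C_0\|U(t)\|_{L^p}$ for all $t$;
\item $|\theta_+-\theta|\le U_+/M$;
\item $\theta_+-\theta=\cD X$ for a stress $X$ with $|X|\le U/\lambda^2$;
\item $\theta_+=\theta$ and $R_+=0$ whenever $\dist(t,\Sigma)>1/\lambda$.
\end{enumerate}
\end{proposition}

The proof occupies Sections \ref{s:curves}--\ref{s:proof}. We first show how it implies the theorems.

\subsection{Proof of the theorems}

\begin{proof}[Proof of Theorem \ref{thm:C} assuming Proposition \ref{p:main}]
We may assume $\e<\dist(\bar\Sigma,\{0,T\})$. Let $Q_0$ be large. We start from the function $\bar\theta$, the stress $\cA\cE(\bar\theta)$, which is bounded by $C\|\cE(\bar\theta)\|_{L^\infty}$, and the constant weight $U_0=\lambda_0^{1/2}K_0^3$. This is a $Q_0$-subsolution, because $\delta_0U_0^2/\lambda_0=K_0^{5/3}$.

Let $Q_{q+1}=(Q_q)_+$. By \eqref{eq:next}, for all $C,c>0$,
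\begin{equation}\label{eq:sum}
\sum_{q\ge0}C^qQ_q^{-c}\to0\qquad\text{as }Q_0\to\infty .
\end{equation}
In particular we may assume $\sum_q1/\lambda_q<\e$. By (d), the proposition can then be applied indefinitely. We get $Q_q$-subsolutions $(\theta_q,R_q,U_q)$ with $\|U_q(t)\|_{L^p}\le C_0^qU_0$, and $\theta_q=\bar\theta$ when $\dist(t,\bar\Sigma)\ge\e$.

Let $s=1/(4J^2)$, so that $\lambda_{q+1}^s\lesssim M_q^{1/2}$. The increment $\theta_{q+1}-\theta_q$ has frequencies at most $\lambda_{q+1}$. Hence (b), (c) and Bernstein's inequality give
\begin{align}
\|\theta_{q+1}-\theta_q\|_{C_tW^{s,p}}&\lesssim M_q^{-1/2}C_0^qU_0,\label{eq:inc1}\\
\|\theta_{q+1}-\theta_q\|_{C_tH^{-\sigma}}&\lesssim\lambda_{q+1}^{2-\sigma}\lambda_q^{-2}C_0^qU_0\lesssim C_0^qK_q^{13}\lambda_q^{1/2-\sigma}\le C_0^qK_q^{-2}.\label{eq:inc2}
\end{align}
So $\theta_q$ converges in $C_tW^{s,p}$ to some $\theta$, and $\theta_q\cT\theta_q\to\theta\,\cT\theta$ in $C_tL^1$. Moreover $\|R_q\|_{L^\infty_tL^1_x}\le C_0^{2q}U_0^2/\lambda_q\to0$. Therefore $\theta$ is a weak solution, and (i) follows from \eqref{eq:inc2} and \eqref{eq:sum}.

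For (ii) we take instead $U_0=1+\sup(|\bar\theta|+|\cT\bar\theta|)$, which does not depend on $Q_0$. We choose $Q_0$ so large that the sum of \eqref{eq:inc1} over $q$ is also at most $\e$. We then choose $\e_0$ so small that $|\cA\cE(\bar\theta)|\le\delta_0/\lambda_0$, and iterate as before.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
For $c\in\R$, the function $ce^{-\nu(2\pi)^\alpha t}\cos(2\pi x_1)$ solves \eqref{eq:SQG}. Take a smooth $\bar\theta$ which equals this function near $t=T$, and equals the local smooth solution with datum $\theta_0$ near $t=0$. Theorem \ref{thm:C} gives a weak solution with the same values as $\bar\theta$ at $0$ and $T$. Different $c$ give different solutions, and \eqref{eq:balance} fails for large $c$. If $\nu=0$ the equation is reversible, so near $t=T$ we may use the local solution with any smooth final value. This proves (i). Point (ii) follows from (i) and Lemma \ref{l:balance}.
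\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
For (i) it suffices to approximate a smooth $\bar\theta$. We extend it to a larger time interval, so that it vanishes near the endpoints, and apply Theorem \ref{thm:C}(i).

For (ii), let $\theta^*$ be a smooth solution and $h\in(0,1)$. Set $\theta^h(t)=(1-h)\theta^*((1-h)t)$ if $\theta^*\ne0$, and $\theta^h=h\cos(2\pi x_1)$ otherwise. Then $\theta^h$ is a solution and $\cH(\theta^h)\ne\cH(\theta^*)$. With a fixed cutoff in time, let $\bar\theta$ interpolate between $\theta^*$ near $t=0$ and $\theta^h$ near $t=T$. As $h\to0$ we have $\bar\theta\to\theta^*$ and $\cE(\bar\theta)\to0$ in $C^\infty$. We conclude by Theorem \ref{thm:C}(ii).
\end{proof}

\section{Approximation of the stress by closed curves}\label{s:curves}

\subsection{Rescaling and notation}
In the rest of the paper $(\theta,R,U)$ is as in Proposition \ref{p:main}, $u=\cT\theta$, and $Q$ is large. We use the variables $(\lambda t,\lambda x)$ and replace $R$ by $\lambda R$. The torus becomes $\T_\lambda=\R^2/\lambda\Z^2$ and $\nu$ becomes $\nu\lambda^{\alpha-1}$. The function $\theta-\bar\theta$ now has frequencies at most $1$, and
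\begin{equation}\label{eq:hyp}
\begin{gathered}
1\le U\le\lambda,\qquad U(t,x)\le U(t,y)(1+|x-y|)^k,\qquad|\partial_tU|\le U^2,\\
|\theta|+|u|\le U,\qquad|R|\le\delta U^2 .
\end{gathered}
\end{equation}
We use the following conventions.
\begin{enumerate}
\item We write $f=O_\ell(g)$ if $|\nabla^rf|\le C_r\,g\,\ell^{-r}$ pointwise for every $r\ge0$. Only space derivatives are involved. We abbreviate $O_*:=O_{1/M}$.
\item A term is \emph{negligible} if, for every $m$, its norm in $L^\infty_tC^m_x$ is at most $C_m\lambda^{-m}$. We write $f\equiv g$ if $f-g$ is negligible. When $g$ comes from a Taylor expansion, the order of the expansion may depend on $m$. In the end only one large value of $m$ is used.
\end{enumerate}
Every quantity below is bounded by a power of $\lambda$, and $Q,M,K$ are positive powers of $\lambda$. So negligible terms stay negligible under products and under the multipliers that we use.

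We shall often use the following consequence of the Poisson summation formula. A Riemann sum of mesh $h$ of a smooth function, compactly supported or periodic, differs from the integral by $O(h^m)$ for every $m$. This estimate can be differentiated with respect to $h$ and to other parameters.

By \eqref{eq:hyp}, if $|f|\le U^j$ with $j\in\{1,2\}$, then for any kernel $\mathcal K$ on $\R^2$
\begin{equation}\label{eq:conv}
|\mathcal K*f|\le U^j\int|\mathcal K(y)|(1+|y|)^{jk}\,dy .
\end{equation}
Let $\Pi$ be a multiplier with smooth, even, compactly supported symbol, equal to $1$ for $|\xi|\le3$. Set $R^0:=\Pi R$. Then
\begin{equation}\label{eq:smooth}
\theta=O_1(U),\qquad u=O_1(U),\qquad R^0=O_1(\delta U^2),\qquad\cE(\theta)\equiv\cD R^0 .
\end{equation}
Indeed, \eqref{eq:conv} applies to $\Pi\theta$, $\Pi u$ and $\Pi R$. Every term of $(1-\Pi)\theta$, $(1-\Pi)u$ and $(1-\Pi)\cE(\theta)$ involves frequencies $|\xi|\ge1$ of $\bar\theta$. These are negligible, because $\bar\theta$ is smooth in the original variables.

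\begin{lemma}\label{l:weighted}
Let $0<\ell\le1$ and let $Z=O_\ell(U)$ be a stress. Then
\[
\cT\cD Z=O_\ell(\ell^{-6}U),\quad B(\theta,\cD Z)=O_\ell(\ell^{-6}U^2),\quad B(\cD Z,\cD Z)=O_\ell(\ell^{-12}U^2).
\]
\end{lemma}

\begin{proof}
Let $z\ge0$. The $r$-th derivatives of the symbol of $e^{-z\Lambda}\cT\cD(1-\Delta)^{-3}$ are bounded by $C_r|\xi|^{2-r}(1+(1+z)|\xi|)^{-6}$. The dyadic piece at frequency $\rho$ therefore has a kernel bounded by $C\rho^4(1+\rho(1+z+|y|))^{-6}$. Summing over $\rho$, the full kernel is bounded by $C(1+z+|y|)^{-4}$. We apply \eqref{eq:conv} to this kernel and to the Poisson kernel, and get
\[
e^{-z\Lambda}\cT\cD Z=O_\ell\big(\ell^{-6}(1+z)^{k-2}U\big),\qquad e^{-z\Lambda}u=O_1\big((1+z)^kU\big).
\]
The integrals in $z$ converge because $2k<1$.
\end{proof}

\subsection{The static problem}
Let $\varphi_0(x)=(x_1^2+4x_2^2)^{1/2}$, and let $\varphi_\beta$ be its rotation by the angle $\beta$. Note that $1\le|\nabla\varphi_\beta|\le2$. Fix a nonzero real $\chi\in C_c^\infty((1/2,1))$ and set
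\[
S_\beta:=\chi(\varphi_\beta)^2\,\frac{\nabla^\perp\varphi_\beta\otimes\nabla^\perp\varphi_\beta}{|\nabla\varphi_\beta|}.
\]
By the coarea formula, $S_\beta$ is a superposition of tangential stresses carried by ellipses, each with constant density. It is supported in the unit ball.

\begin{lemma}\label{l:static}
Let $0<\ell\le1$ and $\ell'=\ell/Q$. Let $G=O_\ell(1)$ be a stress supported in $B_1(0)$. There are at most $CQ^5\ell^{-2}$ triples $(c_\iota,\beta_\iota,y_\iota)$, with $0<c_\iota\le C$ and $|y_\iota|\le2$, and a stress $G'=O_{\ell'}(M^{-1})$ supported in $B_3(0)$, such that
\[
\cD G=\cD\Big(\sum_\iota c_\iota S_{\beta_\iota}\Big(\frac{\cdot-y_\iota}{\ell'}\Big)+G'\Big).
\]
\end{lemma}

\begin{proof}
\textit{Step 1 (two ellipses span).} By symmetry $\int S_0$ is diagonal. By the coarea formula, the difference of its diagonal entries is a positive multiple of
\[
\int_0^{2\pi}\frac{4\sin^2r-\cos^2r}{(4\sin^2r+\cos^2r)^{1/2}}\,dr\ge\int_0^{2\pi}(2\sin^2r-\cos^2r)\,dr>0 .
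\]
Hence $\Gamma_1=\int\mathring S_0$ and $\Gamma_2=\int\mathring S_{\pi/4}$ form a basis of the traceless symmetric matrices.

\textit{Step 2 (deconvolution).} Define an operator on traceless stresses by
\[
\mathcal C(a_1\Gamma_1+a_2\Gamma_2):=(\ell')^{-2}\big(a_1*\mathring S_0(\cdot/\ell')+a_2*\mathring S_{\pi/4}(\cdot/\ell')\big).
\]
By the mean value theorem, $1-\mathcal C$ maps $O_\ell(1)$ into $O_\ell(1/Q)$. It enlarges supports by at most $\ell'$. Define $a_1,a_2$ by $a_1\Gamma_1+a_2\Gamma_2=\sum_{j<J}(1-\mathcal C)^j\mathring G$. Then $a_i=O_\ell(1)$, the $a_i$ are supported in $B_2(0)$, and
\[
\mathring G-\mathcal C(a_1\Gamma_1+a_2\Gamma_2)=(1-\mathcal C)^J\mathring G=O_\ell(M^{-1}).
\]

\textit{Step 3 (discretization).} We replace the convolutions by Riemann sums over $y\in(\ell'/Q)\Z^2$. Up to $O_{\ell'}(M^{-1})$, this identifies $\mathring G$ with the traceless part of
\begin{equation}\label{eq:riem}
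Q^{-2}\sum_y\Big(a_1(y)S_0\Big(\frac{\cdot-y}{\ell'}\Big)+a_2(y)S_{\pi/4}\Big(\frac{\cdot-y}{\ell'}\Big)\Big).
\end{equation}
The sum involves at most $CQ^4\ell^{-2}$ points $y$.

\textit{Step 4 (signs).} The function $\cD S_0$ is odd in $x_2$, and $\cD S_\beta$ is its rotation by $\beta$. So the average $\bar S$ of $S_\beta$ over all angles satisfies $\cD\bar S=0$. Moreover $\sum_{i=0}^{Q-1}S_{2\pi i/Q}=Q\bar S+O_1(M^{-1})$. For each $y$ we add to \eqref{eq:riem} the term
\[
Q^{-2}(|a_1(y)|+|a_2(y)|)\sum_{i=0}^{Q-1}S_{2\pi i/Q}\Big(\frac{\cdot-y}{\ell'}\Big).
\]
At most $CQ^2$ of these terms overlap. Thus their sum lies in the kernel of $\cD$, up to $O_{\ell'}(M^{-1})$. Since $Q\in8\N$, the angles $0$ and $\pi/4$ occur among the $2\pi i/Q$, and all coefficients are now nonnegative. We discard those that vanish.
\end{proof}

\subsection{Boxes, slots and nests}
The curves of Lemma \ref{l:static} cross each other, so they must be used at different times. The appropriate time scale depends on the local size of $U$.

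Let $\tau:=M^{-10}$. For each $x_b\in\Z^2/\lambda\Z^2$, split $\R$ into consecutive intervals $I$ with $\int_IU(t,x_b)\,dt=\tau$. We call $b=(I,x_b)$ a \emph{box}, and set $U_b:=U(\inf I,x_b)$. Since $|\partial_t\log U|\le U$, \eqref{eq:hyp} gives
\[
U\approx U_b\ \text{ on }I\times B_{10}(x_b),\qquad|I|\approx\tau/U_b,\qquad|I|\le\tau .
\]
Let $\eta_b=\eta(\cdot-x_b)$, where the integer translates of $\eta\in C_c^\infty(B_1(0))$ form a partition of unity.

Two boxes are \emph{neighbors} if their intervals meet and their centers are at distance at most $10$. Each box has a bounded number of neighbors, and their intervals have comparable lengths. Going through the boxes one by one, we can therefore choose in each $I$ a subinterval of length $c_0|I|$, disjoint from those already chosen for its neighbors. Here $c_0>0$ is a small constant. We divide this subinterval into $M^3$ equal parts. Their middle thirds are the \emph{slots} of $b$.

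Let $D_t:=\partial_t+u\cdot\nabla$. For a box inside the time domain of $u$, let $\Phi_b$ solve $D_t\Phi_b=0$ with $\Phi_b(\inf I,x)=x$. It preserves area, and by \eqref{eq:smooth} and Gronwall's inequality
\begin{equation}\label{eq:flow}
\Phi_b-x=O_1(\tau)\qquad\text{on }I\times B_6(x_b).
\end{equation}

\begin{definition}
A \emph{nest} $\iota$ consists of a box $b=(I,x_b)$, one of its slots $I_\iota$, an angle $\beta_\iota$, a point $y_\iota$ with $|y_\iota-x_b|\le2$, and a scale $\ell_\iota\in[1/M,1]$. On $I\times B_5(x_b)$ we set
\[
\phi_\iota:=\varphi_{\beta_\iota}(\Phi_b-y_\iota),\qquad
S_\iota:=\chi(\phi_\iota/\ell_\iota)^2\,\frac{\nabla^\perp\phi_\iota\otimes\nabla^\perp\phi_\iota}{|\nabla\phi_\iota|}.
\]
We also fix $\kappa_\iota\in C_c^\infty(I_\iota)$ such that
\begin{equation}\label{eq:kappa}
\int\kappa_\iota^2\,dt=|I|,\qquad|\kappa_\iota|\lesssim M^{3/2},\qquad|\kappa_\iota'|\lesssim M^{15}U_b .
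\end{equation}
\end{definition}

Such a $\kappa_\iota$ exists because $|I_\iota|\approx M^{-3}|I|\approx M^{-13}/U_b$. The stress $S_\iota$ is supported in $B_4(x_b)$, and we extend it by zero. It is a fixed smooth function of $(\Phi_b-y_\iota)/\ell_\iota$, $\nabla\Phi_b$ and $\beta_\iota$. So \eqref{eq:flow} gives
\begin{equation}\label{eq:deform}
S_\iota(t,\cdot)=S_{\beta_\iota}\Big(\frac{\cdot-y_\iota}{\ell_\iota}\Big)+O_{\ell_\iota}(M^{-9})\qquad\text{for }t\in I .
\end{equation}

\subsection{The linear correction}
Let
\[
\cL\vartheta:=\partial_t\vartheta+u\cdot\nabla\vartheta+\cT\vartheta\cdot\nabla\theta=\partial_t\vartheta+2\cD B(\theta,\vartheta).
\]

\begin{proposition}\label{p:linear}
There are finitely many nests $\iota$, no two of them in the same slot of the same box, numbers $0<c_\iota\lesssim\delta U_b^2$, and stresses $Z$ and $R^J$ such that $\vartheta:=-\cD Z$ satisfies
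\begin{equation}\label{eq:linear}
\cD R^0+\cL\vartheta=\cD\Big(\sum_\iota c_\iota\kappa_\iota^2S_\iota+R^J\Big).
\end{equation}
The stress $Z$ is Lipschitz in time, and
\begin{equation}\label{eq:Z}
Z=O_*(M^{-7}\delta U),\qquad\partial_tZ=O_*(U^2),\qquad|R^J|\lesssim K^{-5}\delta U^2 .
\end{equation}
The slots used and the time supports of $Z$ and $R^J$ lie within distance $1$ of $\Sigma$.
\end{proposition}

\begin{proof}
Let $\ell_j=Q^{-j}$, so that $\ell_J=1/M$. For $0\le j\le J$ we construct stresses
\begin{equation}\label{eq:Rj}
R^j=O_{\ell_j}(M^{-j}\delta U^2),
\end{equation}
which vanish when $\dist(t,\Sigma)>j\tau$. The case $j=0$ is \eqref{eq:smooth}.

Let $j<J$, and let $b=(I,x_b)$ be a box whose interval meets the time support of $R^j$. We apply Lemma \ref{l:static}, translated and multiplied by $M^{-j}\delta U_b^2$, to the average $G_b$ of $\eta_bR^j$ over $I$. It gives coefficients $c_\iota\lesssim M^{-j}\delta U_b^2$, angles, centers, and a remainder $G_b'=O_{\ell_{j+1}}(M^{-j-1}\delta U_b^2)$. To each triple we assign the scale $\ell_{j+1}$ and an unused slot of $b$. There are enough slots, since all levels together need at most $CJQ^3M^2\le M^3$ of them.

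For $t\in I$ define, summing over the nests just created,
\[
Y_b:=\eta_bR^j-\sum_\iota c_\iota\kappa_\iota^2S_\iota,\qquad Z_b(t):=\int_{\inf I}^t(Y_b-\bar Y_b)\,dt',
\]
where $\bar Y_b$ is the average of $Y_b$ over $I$. Then $Z_b$ vanishes at both endpoints of $I$, and we extend it by zero. By \eqref{eq:kappa} and Lemma \ref{l:static}, we have $\cD\bar Y_b=\cD G_b''$ with
\[
G_b'':=G_b'+\sum_\iota\frac{c_\iota}{|I|}\int_I\kappa_\iota^2\Big(S_{\beta_\iota}\Big(\frac{\cdot-y_\iota}{\ell_\iota}\Big)-S_\iota\Big)dt=O_{\ell_{j+1}}(M^{-j-1}\delta U_b^2).
\]
The last bound uses \eqref{eq:deform} and the fact that there are at most $M^3$ terms.

Let $Z^j=\sum_bZ_b$ and $\vartheta^j=-\cD Z^j$. The sets $I\times B_4(x_b)$ have bounded overlap, and $|I|U_b\approx M^{-10}$. Hence
\[
Z^j=O_{\ell_{j+1}}(M^{-7-j}\delta U),\qquad\partial_tZ^j=O_{\ell_{j+1}}(M^3\delta U^2).
\]
We set $R^{j+1}:=\sum_b\mathbf 1_IG_b''+2B(\theta,\vartheta^j)$. By Lemma \ref{l:weighted} it satisfies \eqref{eq:Rj} with $j+1$ in place of $j$. By construction,
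\[
\cD R^j+\cL\vartheta^j=\cD\Big(\sum_{\iota\text{ of level }j}c_\iota\kappa_\iota^2S_\iota+R^{j+1}\Big).
\]
It remains to sum over $j<J$, with $Z=\sum_jZ^j$, and to recall that $M^{-J}=K^{-5}$ and $J\tau\le1$.
\end{proof}

\section{The building block}\label{s:block}

In this section we fix a nest and a time in its slot, and we drop the index $\iota$. We write $\chi$ for $\chi(\phi/\ell)$, $\Omega$ for its support, and $v:=|\nabla\phi|$. By \eqref{eq:flow}, on a neighborhood of $\Omega$ of width $\approx1/M$ we have
\[
\tfrac12\le v\le3,\qquad\nabla\phi=O_*(1).
\]

\subsection{A preliminary lemma}

\begin{lemma}\label{l:wkb}
Let $a=O_*(1)$ be supported in $\Omega$, and let $\omega\in\R$ with $K\le|\omega|\le8N$. Let $\fm$ be a symbol bounded by $\lambda^2$ on the frequencies of $\T_\lambda$. Assume that $|\nabla^r\fm|\le C_rA|\omega|^{-r}$ for all $r\ge0$ on $\{|\omega|/8\le|\xi|\le8|\omega|\}$, where $A\le1$. Then the mean of $ae^{i\omega\phi}$ is negligible, and
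\[
\fm(D)(ae^{i\omega\phi})\equiv\big(\fm(\omega\nabla\phi)a+ia'+a''\big)e^{i\omega\phi}.
\]
Here $a'=O_*(AM/|\omega|)$ and $a''=O_*(AM^2/\omega^2)$ are supported in $\Omega$. If $a$ and $\fm$ are real, so is $a'$.
\end{lemma}

\begin{proof}
If $|\xi/\omega|\notin[1/4,4]$, each integration by parts in $\int ae^{i(\omega\phi-\xi\cdot x)}dx$ gains a factor $M/(|\omega|+|\xi|)$. So these frequencies are negligible, and we may replace $\fm$ by a smooth truncation to the annulus in the statement. The kernel $\mathcal K$ of the truncation satisfies $|\mathcal K(y)|\le C_mA\omega^2(1+|\omega y|)^{-m}$ for all $m$. Hence the region $|y|\ge r_0:=(M|\omega|)^{-1/2}$ gives a negligible contribution to the convolution.

For $x$ within distance $r_0$ of $\Omega$, what is left is
\[
e^{i\omega\phi(x)}\int_{|y|\le r_0}\mathcal K(y)e^{-i\omega y\cdot\nabla\phi(x)}G(x,y)\,dy,
\]
where $G(x,y):=a(x-y)e^{i\omega(\phi(x-y)-\phi(x)+y\cdot\nabla\phi(x))}$. We expand $G$ at $y=0$. For $|y|\le r_0$ we have $|\nabla_y^jG|\le C_jr_0^{-j}$. So the Taylor remainder of order $j$ contributes $O((M/|\omega|)^{j/2})$, and each derivative in $x$ costs at most $C|\omega|$. It is therefore negligible. Up to negligible terms, the monomial $y^\gamma$ contributes $e^{i\omega\phi}$ times
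\[
\frac1{\gamma!}\,\partial_y^\gamma G(x,0)\,\big((i\partial)^\gamma\fm\big)(\omega\nabla\phi)=O_*\big(A(M/|\omega|)^{\lceil|\gamma|/2\rceil}\big).
\]
The bound holds because the exponent in $G$ vanishes to second order at $y=0$. These coefficients are supported in $\Omega$. The part of first order in $M/|\omega|$ comes from $|\gamma|=1,2$, and it equals $ia'$ with
\[
a'=-\nabla\fm(\omega\nabla\phi)\cdot\nabla a-\tfrac{\omega}2\,a\,\nabla^2\fm(\omega\nabla\phi):\nabla^2\phi.\qedhere
\]
\end{proof}

\subsection{Ribbon sums}
For $n\in\Z$ let $\omega_n:=nN/K$, and set
\[
E:=\big(1+K|\sin(N\phi/(2K))|\big)^{-1}.
\]
The function $E$ is concentrated on ribbons of width $\approx1/N$, at mutual distance $\approx K/N$.

\begin{definition}
A \emph{ribbon sum of size $A$} is a function $\sum_ng_ne^{i\omega_n\phi}$, where the $g_n$ are supported in $\Omega$, vanish unless $K/3\le|n|\le4K$, and satisfy
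\[
g_n=O_*(A/K),\qquad g_{n+1}-g_n=O_*(A/K^2)\qquad\text{for all }n .
\]
\end{definition}

\begin{lemma}\label{l:ribbon}
Let $g$ be a ribbon sum of size $A\le\lambda^3$.
\begin{enumerate}[label=(\roman*)]
\item $|g|\lesssim AE\,\mathbf 1_\Omega$, and the mean of $g$ is negligible.
\item $\nabla g$ is a ribbon sum of size $AN$. If $h=O_*(A')$ on $\Omega$, then $hg$ is a ribbon sum of size $AA'$.
\item Up to negligible terms, $\cT g$ and $\cA g$ are ribbon sums of sizes $A$ and $AN^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Clearly $|g|\lesssim A$. Moreover $(1-e^{iN\phi/K})g=\sum_n(g_n-g_{n-1})e^{i\omega_n\phi}$ is bounded by $CA/K$. Together with Lemma \ref{l:wkb}, this gives (i). Point (ii) is immediate. For (iii), let $\fm$ be the symbol of $\cT$ or of $\cA$, which is homogeneous of degree $r=0$ or $r=-2$. For $|n|\approx K$ we have $\fm(\omega_n\nabla\phi)=O_*(N^r)$, and its increments in $n$ are $O_*(N^r/K)$. The corrections in Lemma \ref{l:wkb} are smaller by the factor $M/N\le1/K$, so they satisfy both required bounds.
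\end{proof}

\subsection{Self-interaction of the ribbons}
Fix a real even $f\in C_c^\infty(\R)$, supported in $1\le|\zeta|\le2$, with $\int f(\zeta)^2|\zeta|^{-1}d\zeta=2$. The building block is the real function
\begin{equation}\label{eq:W}
W:=\sum_na_ne^{i\omega_n\phi},\qquad a_n:=\frac{\chi v}K\,f(\zeta_n),\qquad\zeta_n:=\frac{nv}K .
\end{equation}
By Poisson summation, $W$ is $\chi$ times a sum over $j\in\Z$ of a fixed profile evaluated at $(N\phi-2\pi Kj)/v$. To first order, this argument is $N$ times the signed distance from a level curve of $\phi$. So the width of each ribbon is constant along it.

The function $W$ is a ribbon sum of size $1$. Since $D_t\phi=0$, we have
\[
D_tv=-v^{-1}\nabla\phi\cdot(\nabla u)\nabla\phi=O_*(U_b),\qquad D_ta_n=K^{-1}\chi\,(D_tv)\,(\zeta f)'(\zeta_n).
\]
Hence
\begin{equation}\label{eq:DtW}
D_tW\ \text{ is a ribbon sum of size }U_b .
\end{equation}
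The next lemma is the key estimate of the paper.

\begin{lemma}\label{l:self}
There is a stress $R_W$ such that
\[
\cT W\cdot\nabla W\equiv\cD\Big(-\frac{S}{NK}+R_W\Big),\qquad|R_W|\lesssim\frac{M^2K}{N^3}\,\mathbf 1_\Omega .
\]
\end{lemma}

\begin{proof}
Let $W_n=a_ne^{i\omega_n\phi}$, so that $W_{-n}=\overline{W_n}$. We split the sum $\sum_{n,n'}\cT W_n\cdot\nabla W_{n'}$ according to the value of $l=n+n'$.

\medskip
\textit{Step 1 (the terms with $l=0$).} By Lemma \ref{l:stress} their sum is $\cD\sum_nB(W_n,\overline{W_n})$, and
\[
B(W_n,\overline{W_n})=-\int_0^\infty\operatorname{Re}(V\otimes\overline V)\,dz,\qquad V:=e^{-z\Lambda}\cT W_n .
\]
The range $z\ge\lambda^2$ is negligible, since nonzero frequencies have $|\xi|\ge1/\lambda$. For $z\le\lambda^2$ we apply Lemma \ref{l:wkb} to the real symbol $\xi^\perp|\xi|^{-1}e^{-z|\xi|}$, with $A=e^{-z|\omega_n|/16}$. We obtain $V\equiv ie^{i\omega_n\phi}(V_0+iV_1+V_2)$, where $V_1$ is real and
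\[
V_0=\pm a_n\frac{\nabla^\perp\phi}v\,e^{-z|\omega_n|v},\qquad|V_j|\lesssim\frac AK\Big(\frac MN\Big)^j\mathbf 1_\Omega .
\]
The mixed terms in $V_0$ and $V_1$ are purely imaginary. Since $|\omega_n|v=N|\zeta_n|$, integration in $z$ gives
\[
B(W_n,\overline{W_n})\equiv-\frac{\chi^2}{2NK^2}\,\frac{f(\zeta_n)^2}{|\zeta_n|}\,\nabla^\perp\phi\otimes\nabla^\perp\phi+O\Big(\frac{M^2}{K^2N^3}\mathbf 1_\Omega\Big).
\]
The $\zeta_n$ form a grid of mesh $v/K$, so $\sum_nf(\zeta_n)^2/|\zeta_n|\equiv2K/v$. The sum over $n$ is therefore $-S/(NK)$, with an error $O(M^2K^{-1}N^{-3}\mathbf 1_\Omega)$.

\medskip
\textit{Step 2 (the terms with $l\ne0$).} By Lemma \ref{l:wkb}, $\Lambda^{-1}W_n\equiv\tilde h_ne^{i\omega_n\phi}$, where
\[
\tilde h_n=h_n+O_*\Big(\frac M{KN^2}\Big),\qquad h_n:=\frac{a_n}{|\omega_n|v}=\frac{\chi v}{KN}\,\frac{f(\zeta_n)}{|\zeta_n|}.
\]
Let $\partial_\parallel:=\nabla^\perp\phi\cdot\nabla$ be the derivative along the curves. Then
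\[
\cT W_n\cdot\nabla W_{n'}\equiv\big(i\omega_n\tilde h_n\,\partial_\parallel a_{n'}-i\omega_{n'}a_{n'}\,\partial_\parallel\tilde h_n+\nabla^\perp\tilde h_n\cdot\nabla a_{n'}\big)e^{i\omega_l\phi}.
\]
We sum over the $O(K)$ pairs with $n+n'=l$. The result is $q_le^{i\omega_l\phi}$, with $q_l$ supported in $\Omega$ and
\[
q_l=i\sum_{n+n'=l}\big(\omega_nh_n\,\partial_\parallel a_{n'}-\omega_{n'}a_{n'}\,\partial_\parallel h_n\big)+O_*\Big(\frac{M^2}{KN}\Big).
\]

\smallskip
\textit{\underline{Claim}. The last sum is negligible.}

\smallskip
Set $F(\zeta)=\zeta f(\zeta)$ and $H(\zeta)=\zeta f(\zeta)/|\zeta|$. The cutoff $\chi$ is a function of $\phi$, so $\partial_\parallel\chi=0$. This is where we need the curves to be closed. It follows that
\[
\begin{aligned}
\omega_nh_n&=\frac\chi KH(\zeta_n),&\qquad\partial_\parallel a_{n'}&=\frac{\chi\,\partial_\parallel v}KF'(\zeta_{n'}),\\
\omega_{n'}a_{n'}&=\frac{N\chi}KF(\zeta_{n'}),&\qquad\partial_\parallel h_n&=\frac{\chi\,\partial_\parallel v}{KN}H'(\zeta_n).
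\end{aligned}
\]
Since $\zeta_{n'}=\zeta_l-\zeta_n$, the sum equals
\[
-\frac{\chi^2\,\partial_\parallel v}{K^2}\sum_n\frac d{d\zeta}\big[H(\zeta)F(\zeta_l-\zeta)\big]\Big|_{\zeta=\zeta_n}.
\]
Up to a factor, this is a Riemann sum of mesh $v/K$ of the derivative of a smooth compactly supported function. The integral of such a derivative is zero, and the Claim follows.

\smallskip
Thus, up to a negligible term, $q_l=O_*(M^2K^{-1}N^{-1})$. Moreover $q_l=0$ for $|l|>8K$. For $l\ne0$, Lemma \ref{l:wkb} gives $q_le^{i\omega_l\phi}\equiv\cD\cA(q_le^{i\omega_l\phi})$. It also shows that, up to a negligible term,
\[
|\cA(q_le^{i\omega_l\phi})|\lesssim\frac{M^2}{KN}\Big(\frac K{lN}\Big)^2\mathbf 1_\Omega .
\]
Summing over $l\ne0$ completes the proof.
\end{proof}

\section{Proof of the Main Proposition \ref{p:main}}\label{s:proof}

We keep the rescaled variables, and we use the nests and the stress $Z$ of Proposition \ref{p:linear}. Let $\tilde I_\iota$ be the open interval whose middle third is $I_\iota$. By the choice of the slots, the cylinders
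\[
\mathcal Q_\iota:=\tilde I_\iota\times B_5(x_b)
\]
are pairwise disjoint. In particular, at most $\lambda^2$ of them meet a given time. We define the perturbation, then the new weight, and finally we estimate the new stress.

\medskip
\textit{Step 1 (the perturbation).} Set
\[
w:=\sum_\iota\gamma_\iota(t)W_\iota,\qquad\gamma_\iota:=(NKc_\iota)^{1/2}\kappa_\iota .
\]
Since $NK\delta=K^{2/3}$, \eqref{eq:kappa} gives
\begin{equation}\label{eq:gamma}
|\gamma_\iota|\lesssim K^{1/3}M^{3/2}U_b,\qquad|\gamma_\iota'|\lesssim K^{1/3}M^{15}U_b^2 .
\end{equation}
By \eqref{eq:Z} and Lemma \ref{l:weighted},
\begin{equation}\label{eq:vartheta}
\vartheta=O_*(\delta U),\qquad\cT\vartheta=O_*(\delta U),\qquad|B(\vartheta,\vartheta)|\lesssim\delta^2U^2 .
\end{equation}
Let $P$ be a smooth, even Fourier cutoff to $|\xi|\le NM$, equal to $1$ for $|\xi|\le NM/2$. We define
\[
X:=P(\cA w-Z),\qquad\theta_+:=\theta+\cD X .
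\]
By \eqref{eq:next}, $\theta_+$ satisfies Point (ii) of Definition \ref{d:sub}. Lemma \ref{l:ribbon}, \eqref{eq:Z} and \eqref{eq:conv} give $|X|\le U$, which is (c).

The functions $w$, $\vartheta$ and their time derivatives are $O_{1/N}(\lambda^3)$, so their frequencies above $NM/2$ are negligible. Their means are negligible too, by Lemma \ref{l:ribbon} and \eqref{eq:DtW}. Therefore
\begin{equation}\label{eq:DX}
\cD X\equiv w+\vartheta,\qquad\partial_t\cD X\equiv\partial_t(w+\vartheta).
\end{equation}

\medskip
\textit{Step 2 (the new weight).} On $\mathcal Q_\iota$ set
\[
d:=\min\Big\{K,\ E_\iota^{-1}+K\dist(x,B_4(x_b))+K\frac{\dist(t,I_\iota)}{|I_\iota|}\Big\},
\]
and set $d:=K$ outside these cylinders. Then $d$ is continuous and $1\le d\le K$. On $\mathcal Q_\iota$ we have $|\nabla\phi_\iota|\lesssim1$, $|\partial_t\phi_\iota|\lesssim U$ and $|I_\iota|^{-1}\lesssim M^{13}U$. So $d$ is Lipschitz, with
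\[
|\nabla d|\lesssim N,\qquad|\partial_td|\lesssim NU .
\]
We define
\[
U_+:=2\,(K/d)^k\,U .
\]
Clearly $2U\le U_+\le\lambda_+$. With $r=|x-y|$, we have
\[
\Big(\frac{U_+(t,x)}{U_+(t,y)}\Big)^{1/k}\le(1+r)\big(1+\min\{CNr,K\}\big)\le1+(1+CN+K)r\le1+NMr .
\]
Moreover $|\partial_tU_+|\le(U+|\partial_td|)U_+\le NMU_+^2$. By \eqref{eq:next}, $U_+$ satisfies Point (i) of Definition \ref{d:sub}.

To prove (a), fix $t\in\tilde I_\iota$. We change variables by $\Phi_b$, which preserves area, and then integrate over the level sets of $\varphi_{\beta_\iota}$. Since $kp<1$,
\[
\int_{B_5(x_b)}(K/d)^{kp}\,dx\lesssim1+\int_0^{20}|\sin(Nr/(2K))|^{-kp}\,r\,dr\lesssim1 .
\]
As $U\approx U_b$ on $\mathcal Q_\iota$ and the cylinders are disjoint, (a) follows.

On the support of $\gamma_\iota\mathbf 1_{\Omega_\iota}$ we have $E_\iota\le1/d$. Since $2k<1$, there we also have
\begin{equation}\label{eq:EU}
U_bE_\iota\lesssim K^{-k}U_+,\qquad U_b^2E_\iota\lesssim K^{-2k}U_+^2 .
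\end{equation}

\medskip
\textit{Step 3 (size of the perturbation).} We combine Lemma \ref{l:ribbon} with \eqref{eq:gamma}--\eqref{eq:EU} and \eqref{eq:KM}, and get
\[
|\cD X|+|\cT\cD X|\lesssim K^{1/3-k}M^{3/2}U_+\le M^{-8}U_+ .
\]
This gives (b). It also gives $|\theta_+|+|\cT\theta_+|\le U+U_+/M\le U_+$.

\medskip
\textit{Step 4 (the new stress).} By \eqref{eq:smooth} and \eqref{eq:DX}, $\cE(\theta_+)\equiv F_1+F_2+F_3+F_4$, where
\[
\begin{aligned}
F_1&=\cD R^0+\cL\vartheta+\cT w\cdot\nabla w,&\qquad F_2&=\cT\vartheta\cdot\nabla\vartheta,\\
F_3&=D_tw+\cT\vartheta\cdot\nabla w+\cT w\cdot\nabla(\theta+\vartheta),&\qquad F_4&=\nu\lambda^{\alpha-1}\Lambda^\alpha\cD X .
\end{aligned}
\]
We show that $F_i\equiv\cD R_i$ for suitable stresses $R_i$.

\smallskip
\emph{The oscillation error.} By Lemma \ref{l:ribbon}, $\cT W_\iota$ is supported in $\Omega_\iota$ up to a negligible term. Since the cylinders are disjoint, the interactions between different nests are negligible. By Lemma \ref{l:self} and the definition of $\gamma_\iota$, the self-interactions cancel the sum in \eqref{eq:linear}. So we can take $R_1=R^J+\sum_\iota\gamma_\iota^2R_{W_\iota}$, and
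\[
|R_1|\lesssim\big(K^{-5}\delta+M^5K^{5/3}N^{-3}\big)U^2\lesssim N^{-2}K^{-4/3}U^2 .
\]

\emph{The corrector error.} We take $R_2=B(\vartheta,\vartheta)$. By \eqref{eq:vartheta}, $|R_2|\lesssim N^{-2}K^{-2/3}U^2$.

\smallskip
\emph{The transport error.} We use \eqref{eq:DtW}, \eqref{eq:gamma}, \eqref{eq:vartheta}, Lemma \ref{l:ribbon} and the inequality $\delta N\le1$. They show that the contribution of each nest to $F_3$ is, up to a negligible term, a ribbon sum of size $K^{1/3}M^{15}U_b^2$. We take $R_3=\cA F_3$. By Lemma \ref{l:ribbon}, \eqref{eq:EU} and \eqref{eq:KM},
\[
|R_3|\lesssim N^{-2}K^{1/3-2k}M^{15}U_+^2\le N^{-2}K^{-1/3}M^{-5}U_+^2 .
\]

\emph{The dissipative error.} We take $R_4=\nu\lambda^{\alpha-1}\Lambda^\alpha X$. By \eqref{eq:conv}, the dyadic piece of $\Lambda^\alpha X$ at frequency $\rho$ is bounded by $C\rho^\alpha(1+\rho^{-1})^kU$. Only the frequencies $1/\lambda\lesssim\rho\lesssim NM$ occur. Hence, by \eqref{eq:kJ},
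\[
|R_4|\lesssim(K^5\lambda^{\alpha-1}+\lambda^{k-1})(\log\lambda)\,U\lesssim K^{-20}U^2 .
\]

\smallskip
The function $F_5:=\cE(\theta_+)-\cD(R_1+\dots+R_4)$ is negligible and has zero mean. We set $R_+:=R_1+\dots+R_4+\cA F_5$, so that $\cE(\theta_+)=\cD R_+$. The four bounds, together with \eqref{eq:KM} and \eqref{eq:next}, give
\[
|R_+|\lesssim\frac{\delta}{NM^5}\,U_+^2\lesssim\frac1{M^3}\,\frac{\delta_+\lambda}{\lambda_+}\,U_+^2 .
\]
For large $Q$ the factor $M^{-3}$ absorbs the constant. In the original variables we obtain $|R_+|\le\delta_+U_+^2/\lambda_+$, which completes Point (iii) of Definition \ref{d:sub}.

Finally, $X$ and all the stresses above vanish at rescaled times farther than $1$ from $\Sigma$, and this is (d). Proposition \ref{p:main} is proved, and with it Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C}. \qed

\begin{thebibliography}{99}

\bibitem{BCK} E.~Bru\`e, M.~Colombo, and A.~Kumar, \emph{Sharp nonuniqueness in the transport equation with Sobolev velocity field}, arXiv:2405.01670.

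\bibitem{BCK2} E.~Bru\`e, M.~Colombo, and A.~Kumar, \emph{Flexibility of two-dimensional Euler flows with integrable vorticity}, preprint (2024).

\bibitem{BJN} E.~Bru\`e, R.~Jin, and Q.-H.~Nguyen, \emph{Flexibility for the SQG equation with an $L^{4/3+}$ active scalar}, preprint.

\bibitem{BSV} T.~Buckmaster, S.~Shkoller, and V.~Vicol, \emph{Nonuniqueness of weak solutions to the SQG equation}, Comm. Pure Appl. Math. 72 (2019).

\bibitem{BV} T.~Buckmaster and V.~Vicol, \emph{Nonuniqueness of weak solutions to the Navier--Stokes equation}, Ann. of Math. 189 (2019).

\bibitem{CFMS} \'A.~Castro, D.~Faraco, F.~Mengual, and M.~Solera, \emph{Unstable vortices, sharp non-uniqueness with forcing, and global smooth solutions for the SQG equation}, preprint (2025).

\bibitem{CL} A.~Cheskidov and X.~Luo, \emph{Sharp nonuniqueness for the Navier--Stokes equations}, Invent. Math. 229 (2022).

\bibitem{CM} F.~Cianfrocca and S.~Modena, \emph{On some typicality and density results for nonsmooth vector fields and the associated ODE and continuity equation}, arXiv:2507.22754.

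\bibitem{Co} M.~P.~Coiculescu, \emph{Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$}, Parts I and II, arXiv:2610.30655 and arXiv:2611.10211.

\bibitem{CCK} M.~Colombo, R.~Colombo, and A.~Kumar, \emph{A convex integration scheme for the continuity equation past the Sobolev embedding threshold}, arXiv:2504.03578.

\bibitem{CS} R.~Colombo and M.~Sorella, \emph{On the optimal uniqueness of signed solutions for the continuity equation with Sobolev velocity fields}, arXiv:2612.02149.

\bibitem{CMT} P.~Constantin, A.~Majda, and E.~Tabak, \emph{Formation of strong fronts in the 2-D quasigeostrophic thermal active scalar}, Nonlinearity 7 (1994).

\bibitem{CC} A.~C\'ordoba and D.~C\'ordoba, \emph{A maximum principle applied to quasi-geostrophic equations}, Comm. Math. Phys. 249 (2004).

\bibitem{DGR} M.~Dai, V.~Giri, and R.-O.~Radu, \emph{An Onsager-type theorem for SQG}, preprint (2024).

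\bibitem{DLS} C.~De~Lellis and L.~Sz\'ekelyhidi~Jr., \emph{The $h$-principle and the equations of fluid dynamics}, Bull. Amer. Math. Soc. 49 (2012).

\bibitem{GKN} V.~Giri, H.~Kwon, and M.~Novack, \emph{A wavelet-inspired $L^3$-based convex integration framework for the Euler equations}, Ann. PDE 10 (2024).

\bibitem{GR} V.~Giri and R.-O.~Radu, \emph{The Onsager conjecture in 2D: a Newton--Nash iteration}, Invent. Math. 238 (2024).

\bibitem{HQSZ} T.~Y.~Hou, X.~Qin, P.~Song, and W.~Zhang, \emph{Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity}, arXiv:2610.40553.

\bibitem{H} L.~Huysmans, \emph{The sharp well-posedness threshold for transport and applications to fluid equations}, arXiv:2612.05928.

\bibitem{IM} P.~Isett and A.~Ma, \emph{A direct approach to nonuniqueness and failure of compactness for the SQG equation}, Nonlinearity 34 (2021).

\bibitem{IV} P.~Isett and V.~Vicol, \emph{H\"older continuous solutions of active scalar equations}, Ann. PDE 1 (2015).

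\bibitem{LI} S.-Z.~Looi and P.~Isett, \emph{A proof of Onsager's conjecture for the SQG equation}, preprint (2024).

\bibitem{Ma} F.~Marchand, \emph{Existence and regularity of weak solutions to the quasi-geostrophic equations in the spaces $L^p$ or $\dot H^{-1/2}$}, Comm. Math. Phys. 277 (2008).

\bibitem{MS} S.~Modena and L.~Sz\'ekelyhidi~Jr., \emph{Non-uniqueness for the transport equation with Sobolev vector fields}, Ann. PDE 4 (2018).

\bibitem{NV} M.~Novack and V.~Vic, \emph{An intermittent Onsager theorem}, Invent. Math. 233 (2023).

\bibitem{R} S.~Resnick, \emph{Dynamical problems in non-linear advective partial differential equations}, Ph.D. thesis, University of Chicago, 1995.

\end{thebibliography}

\end{document}
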